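\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\nucdim}{\operatorname{dim_{nuc}}}
\newcommand{\abdim}{\operatorname{dim_{ab}}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Nuclear dimension and commutative subquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
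\keywords{Nuclear dimension, covering dimension, graph algebras}
\subjclass[2020]{Primary: 46L35}

\begin{document}

\begin{abstract}
Let $A$ be a separable $C^*$-algebra of finite nuclear dimension that is not
approximately finite dimensional. We prove that its nuclear dimension is the larger
of~1 and the supremum of $\dim X$ over all commutative hereditary subalgebras $C_0(X)$
of quotients of $A$. In particular, nuclear dimension is subadditive for tensor products.
\end{abstract}

\maketitle

\section{Introduction}

Nuclear dimension, due to Winter and Zacharias \cite{WZ}, extends covering dimension
from spaces to nuclear $C^*$-algebras. An algebra has nuclear dimension at most $n$ if
its identity map is a point-norm limit of sums of $n+1$ maps $\varphi_i\psi_i$, called
colours. Here $\psi_i$ is a completely positive contraction into a finite-dimensional
algebra and $\varphi_i$ is a completely positive contraction of order zero.

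Commutative algebras realise every value, but the finite values found elsewhere have been
strikingly small. Ruiz, Sims and Tomforde \cite{RST} showed that a purely infinite graph
algebra with finitely many ideals has nuclear dimension~1, however many ideals there are.
Bosa, Gabe, Sims and White \cite{BGSW} extended this to all separable nuclear
$\Oo_\infty$-stable algebras. Tikuisis and Winter \cite{TW} found a bound for
$C(X)\otimes\Zz$ that does not depend on $X$. For simple algebras only the values $0$, $1$
and $\infty$ occur \cite{CE,CETWW}, and a recent preprint \cite{OAI} proves the same for
separable algebras without elementary subquotients.

Much less is known when elementary subquotients are present. Even the Toeplitz algebra
needed a new idea, due to Brake and Winter \cite{BW}; further extensions are treated in
\cite{ENSW,GT}. Most recently, Evington, Faurot and Schafhauser \cite{EFS} bounded the
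nuclear dimension of every graph algebra by~2. They left the exact value open for some
graphs with two vertices.

There is one evident source of lower bounds. Write $\abdim(A)$ for the supremum of
$\dim X$ over all $X$ such that $C_0(X)$ is a hereditary subalgebra of a quotient of $A$,
with the value $0$ if there is no such nonempty $X$. The permanence results of \cite{WZ}
give $\abdim(A)\le\nucdim(A)$. Here we prove that if $A$ is separable, is not AF and has
finite nuclear dimension, then
\[
\nucdim(A)=\max\{1,\abdim(A)\}.
\]
The case $\abdim(A)\le1$ answers Problem~LXXXI of \cite{STW}. The formula also gives
$\nucdim(A\otimes B)\le\nucdim(A)+\nucdim(B)$, in place of the multiplicative estimate of
\cite{WZ}. The expected values for extensions and graph algebras follow as well. We do not
address the question of when nuclear dimension is finite.

The proof has two parts. We first find $n+1$ colours that are correct apart from an error
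of small rank. We then remove this error, using the fact that a colour absorbs any error
that is small compared with each of its spectral subspaces. Most of the work goes into
creating such spectral subspaces in all the colours at once, without changing their sum.

Several ingredients have precedents. Positive contractions of full spectrum reduce
dimension in \cite{BBSTWW,TW}, and one colour absorbs an overlap in \cite{BW,EFS}. The
transfer of comparison through finite-dimensional approximations is Robert's
\cite{Robert}. Full orthogonal central sequences were singled out in \cite{RT}, and
constructed in \cite{OAI} by a method different from that of
Proposition~\ref{prp:separate}. Our tilings use the exhaustion arguments of
\cite{OW,Winter12} and the finite union argument of \cite{BD}. Lemmas \ref{lem:slide}
and~\ref{lem:list} use ideas of Berg \cite{Berg} and Voiculescu \cite{Voiculescu}.

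Section~\ref{sec:charts} collects facts about ultraproducts of algebras of bounded nuclear
dimension. Section~\ref{sec:tilings} constructs the approximations up to small rank; it is
the only place where $\abdim$ enters the proof. Section~\ref{sec:absorb} contains the
absorption result. Sections \ref{sec:supply} and~\ref{sec:receivers} prepare the spectral
subspaces, and Section~\ref{sec:main} inserts them and proves the formula.
Section~\ref{sec:consequences} records consequences.

\section{Charts and deep ideals}\label{sec:charts}

In this section we show that, when nuclear dimension is bounded, elements of very small
rank can be moved into orthogonal positions.

For positive contractions, $a\prec b$ means $ba=a$. We write $\her(a)$, $\gen a$ and $[a]$
for the hereditary subalgebra, closed ideal and Cuntz class determined by $a$. The
\emph{rank} $\rk a$ is the function $\tau\mapsto d_\tau(a)$ on lower semicontinuous traces
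with values in $[0,\infty]$. We use the same notation for Hilbert modules. By
\cite[Theorem~1 and Lemma~1]{Robert}, in an algebra of nuclear dimension at most $m$,
\begin{equation}\label{eq:robert}
2\rk a\le\rk b_j\quad(0\le j\le m)\qquad\Longrightarrow\qquad[a]\le[b_0]+\dots+[b_m].
\end{equation}

Fix $m$, put $\theta=1/(2m+2)$, and let $\Ab=\prod_\omega A_N$ be an ultraproduct of unital
algebras of nuclear dimension at most $m$. \emph{Saturation} refers to Kirchberg's
$\varepsilon$-test \cite[Lemma~3.1]{KR}: countably many conditions can be met exactly if
any finitely many of them can be met approximately. Order-zero maps on finite-dimensional
algebras lift to the coordinates.

Elements and modules are always chosen \emph{with room}. This means that $a$ comes with
$a\prec a^+\prec a^{++}\prec\cdots$ satisfying the same upper estimates. Since
$[a^+]\le[b]$ in $\Ab$ gives $[a_N]\le[b_N]$ for $\omega$-most $N$, Cuntz inequalities and
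module isometries then pass to coordinates. The letters $f,g$ denote positive contractions
in $C_c(0,1]$.

\begin{dfn}
A \emph{chart} for a unital subalgebra $T\subseteq\Ab$ consists of an ultraproduct
$\FF=\prod_\omega F_N$ of finite-dimensional algebras and order-zero contractions
$\psi:T\to\FF$ and $\varphi:\FF\to\Ab$, defined coordinatewise, such that
$\varphi\psi(a)=ca$ for some $c\in\Ab\cap T'$. We put $t=\varphi(1)$ and $e=\psi(1)$, and
write $g(t)x\in\Ab$ and $f(e)a\in\FF$ for the order-zero functional calculus. Thus $c=te$
and $a\cdot g(t)(f(e)x)=g(t)((f(e)a)x)$. A \emph{summand} is a matrix summand of some $F_N$.
\end{dfn}

\begin{lem}\label{lem:charts}
Let $T$ be generated by a countable set and the ranges of finitely many charts. Then $T$
has $m+1$ charts with $\sum_jc_j=1$. If $I_N\lhd A_N$ have nuclear dimension at most $n$
and $u\in T'\cap\prod_\omega I_N$ is a positive contraction, then $T$ has $n+1$ charts with
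$\sum_jc_j=u$.
\end{lem}
\begin{proof}
The first statement is the case $u=1$ of the second. By \cite[Proposition~3.2]{WZ}, the
downward maps in approximations of $I_N$ can be taken approximately of order zero on any
compact set. Compose them with $a\mapsto u_N^{1/2}au_N^{1/2}$. Each $\varphi_j\psi_j$ is
dominated by the inclusion of $T$. By Arveson's Radon--Nikodym theorem it is therefore
multiplication by an element commuting with $T$.
\end{proof}

We use three facts about such a system of $m+1$ charts.
\begin{itemize}
\item[(C1)] If $f=1$ on $[\theta,1]$, then $\sum_jf(t_j)f(e_j)\ge\frac12$. Hence
$[a]\le\sum_j[f(t_j)f(e_j)a]$ for $a\in T_+$.
\item[(C2)] The maps $a\mapsto f(e)a$ and $x\mapsto g(t)x$ preserve Cuntz inequalities, and
$g(t)\her(f(e)a)\subseteq\her(a)$. Projections in $\FF$ are compared by their ranks in the
summands.
\item[(C3)] If $x\prec y$ in $\FF$, there is a projection $p$ with $x\prec p\in\her(y)$.
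\end{itemize}
When applying (C2), we include in $T$ elements witnessing the inequalities concerned.

\begin{dfn}
Write $z\ll b$ if there is $C$ such that $k[z]\le C[b]$ for all $k\in\NN$. The \emph{deep
ideal} $I_\infty$ of an ideal $I\lhd\Ab$ is the closure of the set of $x$ such that
$x^*x\ll b$ for some positive $b$ in the Pedersen ideal of $I$.
\end{dfn}

By \eqref{eq:robert}, if $\rk a_N\le o(1)\rk b_N$ then $a\in\gen{b^+}_\infty$. Conversely,
$a^+\in\gen b_\infty$ implies $\rk a_N\le o(1)\rk b_N$.

\begin{lem}\label{lem:deep}
We have $(I+J)_\infty=I_\infty+J_\infty$ and $(I_\infty)_\infty=I_\infty$.
\end{lem}
\begin{proof}
Let $z\ll b$ and $\varepsilon>0$. Then (C1)--(C3) give projections $p_j,q_j\in\FF_j$ with
\begin{equation}\label{eq:pq}
\begin{gathered}
{}[(z-\varepsilon)_+]\le\sum_j[f(t_j)p_j],\qquad q_j\in\her(f^{++}(e_j)b^+),\\
k[p_j]\le[q_j]\quad\text{for all }k\in\NN.
\end{gathered}
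\end{equation}
If $b=b_1+b_2$, we can use instead the direct sum of the projections belonging to $b_1$ and
$b_2$. Splitting $p_j$ according to which of the two has the larger rank in each summand
proves the first identity. For the second, choose $p_j'\le q_j$ whose rank is a slowly
growing multiple of that of $p_j$. Then $f(t_j)p_j\ll f(t_j)p_j'$ and
$f^+(t_j)p_j'\ll b^+$.
\end{proof}

\begin{prp}\label{prp:separate}
Let $T\subseteq\Ab$ be separable, $b_1,\dots,b_P\in T_+$, $z_p\in\gen{b_p}_\infty$ and
$\varepsilon>0$. There are mutually orthogonal positive contractions
$c_0,\dots,c_P\in\Ab\cap T'$ such that $z_p$ is within $\varepsilon$ of
$\gen{c_pb_p}_\infty$ for $p\ge1$, and $\gen{c_0a}=\gen a$ for all $a\in T_+$.
\end{prp}
\begin{proof}
By induction we may take $P=1$. By Lemma~\ref{lem:deep} it suffices, given a positive
$z\ll b$, to arrange that $(z-2\varepsilon)_+\in\gen{c_1b^+}$.

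We first construct matrix units in $T'$. Fix $j$ and take $p_j,q_j$ from \eqref{eq:pq}. A
self-adjoint contraction on $\CC^R$ is within $\delta$ of a scalar on a subspace of
dimension at least $\delta R/3$. So finitely many elements of $\psi_j(T)$ compress almost
to scalars, in each summand, on a subprojection of $q_j$ that still contains $m+2$ copies
of $p_j$. Saturation gives $x_0,\dots,x_{m+1}\in\overline{b^+\Ab}$ with
\[
x_0^*x_0=f(t_j)p_j,\qquad x_i^*ax_{i'}=\delta_{ii'}x_0^*ax_0\quad(a\in T).
\]
The maps $ax_0y\mapsto ax_iy$ are $T$-equivariant isometries of $\overline{Tx_0\Ab}$ with
orthogonal ranges. Compose them with a quasicentral approximate identity of the ideal
generated by $x_0x_0^*$ in $C^*(T,x_0x_0^*)$, and use saturation. This gives contractions
$v_i\in T'$ with $v_i^*v_{i'}=\delta_{ii'}v_0^*v_0$ and $v_0^*v_0x_0=x_0$. Put
$a_j=(v_0^*v_0)^2b^+$. Then $(z-\varepsilon)_+\in\sum_j\gen{a_j}$.

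For self-adjoint $y\in T'$ put $d_i(y)=(v_i^*yv_i-v_0^*yv_0)b^+$. We claim that, given
$\delta>0$, there are arbitrarily small self-adjoint perturbations $y'\in T'$ of $y$ with
$(a_j-\delta)_+\in\gen{d_1(y'),\dots,d_{m+1}(y')}$. Take new charts, indexed by
$1\le i\le m+1$, for an algebra containing $T$, $y$ and the $v_i$. Given $\zeta>0$, we have
\[
[a_j]\le[\,|d_i(y)|\,]+[\,|d_i(y)+\zeta a_j|\,].
\]
Transfer this to projections in $\FF_i$ by (C2) and (C3). Let $r_i$ be the central
projection onto the summands where the second term has the larger rank, and put
\[
g_i=f(t_i)f(e_i)r_i,\qquad y'=y+\zeta\sum_ig_iv_iv_i^*.
\]
Here $f=1$ on the supports of the functions just used. Then $d_i(y')=d_i(y)+\zeta g_ia_j$.
In every summand of the $i$th chart this agrees with the term of larger rank, so (C1)
proves the claim.

The set $\{\pi:\|\pi(z)\|\ge2\varepsilon\}$ of irreducible representations is compact, and
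nonvanishing on a compact set survives small perturbations. Apply the claim for
$j=0,\dots,m$ in turn. We obtain $y$ such that, for each $\pi$ in this set, $\pi(y)$ fails
to commute with some $\pi(v_i)$ on the range of $\pi(b^+)$. So
\[
(y-\alpha-\delta)_+\,v\,(\alpha-y)_+
\]
is nonzero on that range for some $\alpha$, some $\delta>0$ and some $v\in\{v_i,v_i^*\}$.
By compactness, finitely many such elements $w$ suffice, with a common $\delta$. Put
$c=\sum w^*w\in T'$. Shrinking $\varepsilon$ at the outset, we get
$(z-2\varepsilon)_+\in\gen{(c-\delta')_+b^+}$ for some $\delta'>0$.

Now let $a\in T_+$ and $\pi(a)\ne0$. The closed range of $\pi(a)$ is invariant under $T'$.
It contains a unit vector in the spectral subspace of $y$ within $\delta/2$ of the top of
the spectrum of $y$ on that range. Every $w$ kills this vector. So we can take
$c_0=(1-c/\delta')_+$, and let $c_1$ be a multiple of $(c-\delta')_+$.
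\end{proof}

Recall \emph{excision}, which combines Kadison transitivity with \cite{AAP}. Let $\pi$ be
an irreducible representation of a $C^*$-algebra $B$, and $K$ a finite-dimensional subspace
of its Hilbert space. Then there are $x\in B_+$ with $\pi(x)\ne0$ and an isometry
$K\otimes\overline{xB}\to B$, along which finitely many given elements $a$ compress as
nearly as we like to the compressions of $\pi(a)\otimes1$.

\begin{cor}\label{cor:global}
Let $T\subseteq\Ab$ be finite and $\delta>0$. For each irreducible representation $\pi$ of
$\Ab$ fix a finite-dimensional subspace $K_\pi$, and put $K_\pi^+=K_\pi+\pi(T)K_\pi$. There
are ideals $I_\pi\not\subseteq\ker\pi$ with the following property. Given finitely many
$\pi$, positive $z_\pi\in(I_\pi)_\infty$, $\varepsilon>0$ and $R\in\NN$, there is an isometry
\[
\Omega:\bigoplus_\pi K_\pi^+\otimes\CC^R\otimes\overline{(z_\pi-\varepsilon)_+\Ab}\to\Ab
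\]
such that $a\Omega$ is within $\delta$ of $\Omega\bigoplus_\pi(\pi(a)\otimes1\otimes1)$ on
the submodule determined by the $K_\pi$, for all $a\in T$.
\end{cor}
\begin{proof}
Excise on $K_\pi^+$ to get $x_\pi$, and put $I_\pi=\gen{x_\pi}$.
Proposition~\ref{prp:separate} gives $R(m+1)$ elements $c$ for each $\pi$, all orthogonal,
that commute with $T$ and with the elements implementing the excisions. By
\eqref{eq:robert}, each group of $m+1$ modules $\overline{cx_\pi\Ab}$ contains a copy of
$\overline{(z_\pi-\varepsilon)_+\Ab}$. The excision errors for different copies have
orthogonal ranges, so they do not accumulate.
\end{proof}

\section{Approximation up to small rank}\label{sec:tilings}

In this section we produce the right number of colours, at the cost of an error of small
rank. Let $A$ be separable and unital with $\nucdim(A)\le m$. Fix finitely many pairs
$k_l\prec k_l^+$ in $A$. The $A_N$ will be quotients of $A$.

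Suppose that $k_l\prec k_l'\prec k_l^+$. A \emph{weight} is a functional
$\tau(x)=\lim_\omega\tau_N(k_l^{1/2}x_Nk_l^{1/2})$, where the $\tau_N$ are traces with
$d_{\tau_N}(k_l')\le1$. Weights are tracial on $\Ab\cap A'$. An element $x\in\Ab\cap A'$ is
\emph{null} if $\tau(|x|)=0$ for all weights, for some choice of the $k_l'$. By Chebyshev's
inequality, $xk_l\in\gen{k_l^+}_\infty$ in that case. A positive contraction $x$ is
\emph{sharp} if $x-x^2$ is null. We keep $k_l'$ fixed during each use of saturation. It is
enlarged only finitely often, when we pass through a system of charts.

\begin{dfn}
A positive contraction $h\in\Ab\cap A'$ is \emph{tiled} if there is a chart for $A$ such
that $h$ commutes with $\varphi(\FF)$, and $h(1-c)$ and $t(e-e^2)$ are null.
\end{dfn}

We may always \emph{shrink} such a chart. To do so, replace $t,e$ by $f(t),f(e)$, where
$f(1)=1$ and $f=0$ near $[0,\frac12]$, and cut $\FF$ down to a corner on which
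$e\ge\frac12$. The new chart lies where the old $c$ is at least $\frac14$.

We prove the following theorem at the end of the section.

\begin{thm}\label{thm:tiled}
If $\abdim(A)\le n$, then the identity of $A_\omega$ is a sum of $n+1$ tiled elements.
\end{thm}

We also need weights inside a second chart $(\GG,t',e')$, on the region $e'\ge\eta/2$ for a
given $\eta>0$. There $A$ acts multiplicatively. Let $R_{l\beta}$ be the rank, in the
summand $\beta$, of a projection supplied by (C3) for $f(e')k_l'$. The weights on $\GG$ are
the limits of the functionals
\[
x\mapsto\sum_l\operatorname{Tr}_\beta(k_l^{1/2}xk_l^{1/2})/R_{l\beta},
\]
with zero terms omitted. By (C2), nullity passes from $\Ab$ to $\GG$ and back.

Below, $(D,c)$ is either $(A,1)$ or the pair $(\varphi(\FF),te)$ of a chart for $A$. In
both cases $cx$ commutes with $A$ whenever $x$ commutes with $D$.

\begin{lem}\label{lem:cells}
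Let $y_1,\dots,y_p$ be commuting positive contractions in $D'$, and let $(\GG,t',e')$ be a
chart for an algebra containing $A$, $D$ and the $y_i$. There are finitely many orthogonal
positive contractions $r_\alpha\in\GG$, on each of which $e'$ and the $y_i$ are within
$\eta$ of constants, such that $c(r_\alpha-r_\alpha^2)$ is null and
$c(1-\sum_\alpha r_\alpha)$ is null on $e'\ge\eta$. They commute with $D$, and with any
given separable set commuting with $e'$ and the $y_i$.
\end{lem}
\begin{proof}
Remove a periodic family of narrow gaps from the axis of each variable. Among $J$ disjoint
translates of the gaps, one has weight $O(1/J)$ in a given summand. Use that translate in
that summand, and take products of functions that change only in the gaps. Then let
$J\to\infty$ and use saturation.
\end{proof}

\begin{lem}\label{lem:exhaust}
Let $r$ be a sharp element of $\Ab$ or of $\GG$, commuting with a countable set
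$Y\subseteq A'$. Suppose that for every sharp $r'\in\her(r)\cap Y'$, all self-adjoint
$b_1,\dots,b_P\in A$ and $\varepsilon>0$, there are orthogonal sharp
$r_o\in\her(r')\cap Y'$ with
\begin{equation}\label{eq:select}
\sum_o\tau(r_ob_o)\ge\frac1P\sum_o\tau(r'b_o)-\varepsilon\qquad\text{for all weights }\tau.
\end{equation}
Then there is a chart for $A$ with range in $\her(r)\cap Y'$ such that $c-r$ and $t(e-e^2)$
are null. The dimensions of its algebras $F_N$ may grow as slowly as we like.
\end{lem}
\begin{proof}
Take $m+1$ charts for $A$ in $A_\omega$ and pass to a remote coordinate. Let
$f_1,\dots,f_J$ rise from $0$ to $1$ on disjoint subintervals of $[\theta/2,\theta]$. For
$o=(j,\alpha)$ put
\[
a_o=f_\alpha(t_j)f_\alpha(e_j)\in A,\qquad b_o=a_o-\sqrt J(a_o-a_o^2).
\]
The average of the $a_o-a_o^2$ is at most $2/J$. So by (C1) the average of the $b_o$
exceeds $\theta/2$ for large $J$. Apply \eqref{eq:select} with $r'=f(r)$, where $f(1)=1$.
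The maps $x\mapsto r_of_\alpha(t_j)x$ have orthogonal ranges. They form an approximate
chart with $c=\sum_or_oa_o$, and
\[
\tau(c)-\sqrt J\,\tau(c-c^2)\ge\tfrac\theta2\tau(r)-\varepsilon.
\]
By saturation there is a chart with $c$ sharp and $\tau(c)\ge\frac\theta2\tau(r)$, with any
prescribed slow growth. Note that $t(e-e^2)\le c-c^2$. Shrink this chart, and repeat the
argument in the part of $r$ where $c<\frac14$. The uncovered weight decreases
geometrically, so saturation finishes the proof.
\end{proof}

In $\GG$, with $Y=\emptyset$, condition \eqref{eq:select} always holds: choose the best $o$
in each summand. In $\Ab$ it comes from the next lemma. Call an ideal
$\II=\prod_\omega I_N$ \emph{diffuse} if, in every irreducible representation of $I_N$,
each $k_l'$ has rank $0$ or rank greater than $N$. Here $k_l'$ is the initial choice.

\begin{lem}\label{lem:sharpen}
Let $\II$ be diffuse. If $D=\varphi(\FF)$, assume that $\dim F_N=o(N)$. Let
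$Y\subseteq D'$ be a separable unital commutative algebra, and $y\in Y\cap\II$ a positive
contraction. There is a positive contraction $\bar y\in\II\cap D'\cap Y'$ such that
$c(\bar y-\bar y^2)$ is null and $\tau(c\bar yx)=\tau(cyx)$ for all weights and all
$x\in YA$.
\end{lem}
\begin{proof}
We first find a positive contraction $d\in D'\cap Y'$ such that
\begin{equation}\label{eq:variance}
\tau(cdxa)=\theta\tau(cxa),\qquad\tau(cd^2x)\ge2\theta^2\tau(cx)
\end{equation}
for positive $x\in Y\cap\II$ and $a\in A$. Take $m+1$ charts $(\GG_j,t_j',e_j')$ for
$C^*(A,D,Y)$. Apply Lemma~\ref{lem:cells} to finitely many elements of $Y$, together with
$t$ if $D=\varphi(\FF)$. If $D=A$, apply Lemma~\ref{lem:exhaust} to each $r_\alpha$ as well.

Modulo null elements and $\eta$, the algebra $D$ and the chosen variables now act in each
summand through an algebra of dimension $o(N)$. Divide each of its multiplicity spaces into
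$1/\theta$ equal parts. The remainders have total dimension $o(N)$.

By excision, any cut-down of $k_l^{1/2}x_Nk_l^{1/2}$ lies in the ideal generated by
finitely many $z$ with $N[z]\le[k_l']$. So, if the charts are fine enough at each
coordinate, $R_{l\beta}\ge N$ in every summand that meets it. The remainders therefore
contribute nothing to \eqref{eq:variance}.

Let $p_j\in\GG_j$ be the first part, multiplied by the cut-offs just constructed, and put
$d=\sum_j\varphi_j'(e_j'^{1/2}p_je_j'^{1/2})$. Letting $\eta\to0$ and using saturation
gives the commutation relations and the first part of \eqref{eq:variance}. The cross terms
in $\tau(cd^2x)$ are nonnegative by traciality. The diagonal terms add up to
$\theta\sum_j\tau(c\,c_j'^2x)$, and $\sum_jc_j'^2\ge1/(m+1)=2\theta$. This proves
\eqref{eq:variance}.

Now $y'=y+(y-y^2)(d-\theta)$ is a positive contraction in $\II$ with
$\tau(cy'x)=\tau(cyx)$ for $x\in YA$. By \eqref{eq:variance} and the Cauchy--Schwarz
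inequality,
\[
\tau(c(y'-y'^2))\le\tau(c(y-y^2))-\theta^2\tau(c(y-y^2))^2.
\]
Adjoin $d$ to $Y$, iterate, and use saturation.
\end{proof}

Applied to $r/2$, the lemma splits a sharp $r\in\II\cap A'$ into two orthogonal sharp parts
$r_1,r_2$ with $\tau(r_ia)=\frac12\tau(ra)$ for $a\in A$. Repeated halving gives
\eqref{eq:select}. So Lemma~\ref{lem:exhaust} applies in $\II$ whenever $Y$ is commutative.

\begin{prp}\label{prp:layer}
Suppose that $\II$ is diffuse, or that $\nucdim(I_N)\le n$ for all $N$. If the identity of
$\Ab/\II$ is a sum of $n+1$ elements tiled by charts with $\dim F_N=o(N)$, then so is the
identity of $\Ab$.
\end{prp}
\begin{proof}
Lift the elements, the charts and the witnesses of nullity. Choose $u^-\prec u$ in $\II$
from quasicentral approximate identities, so that they commute with the lifts and $1-u^-$
annihilates the errors in the lifted relations. Multiply the elements by $1-u$ and the maps
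$\varphi$ by $1-u^-$. This gives tiled elements $H_i$ with sum $1-u$.

Suppose that $\nucdim(I_N)\le n$. Lemma~\ref{lem:charts} gives $n+1$ charts for all these
data, with sum $u$. We show that $h=H+t'e'$ is tiled, where $H$ is tiled by $(\FF,t,e)$ and
$(\GG,t',e')$ is one of the new charts. Fix $\eta>0$.

As in Lemma~\ref{lem:cells}, choose in each summand of $\GG$ a function of $t$ that rises
from $0$ to $1$ in a gap of small weight inside $[\frac14,\frac12]$. Saturation gives
$\chi\in\GG$ commuting with $\varphi(\FF)$, $H$ and $e'$. On the region $e'\ge\eta/2$, the
element $\chi e$ is sharp, and $\chi=1$ where $t\ge\frac12$. Replace $t$ by
\[
f(t)+(1-f(t))\,g(t')\chi,
\]
where $f=0$ on $[0,\frac12]$, $f(1)=1$ and $g=1$ on $[\eta,1]$. Then shrink the chart. It
still commutes with $h$.

Next apply Lemma~\ref{lem:cells} to $H$, with the $r_\alpha$ commuting with $\chi$. Apply
Lemma~\ref{lem:exhaust} to the part of each $r_\alpha$ where $\chi e<\frac18$, and carry
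the resulting charts to $\Ab$ by $g(t')$. They are orthogonal to each other and to the
first chart. They commute with $h$ up to $O(\eta)$, because $H$ and $e'$ are almost
constant on each. Modulo null elements, all these charts together cover both the support of
$H$ and the region $t'e'\ge\eta$. Saturation shows that $h$ is tiled.

Suppose instead that $\II$ is diffuse. It suffices to tile $h=H_0+u$. Choose
$u\prec v_1\prec v_2\prec v_3$ in $\II$, commuting with all the data. Let $f=1$ near $1$,
and apply Lemma~\ref{lem:sharpen} to $y=f(t)v_3$, with $D=\varphi(\FF)$ and
$Y=C^*(1,t,H_0,u,v_1,v_2,v_3)$. Replace $t$ by
\[
f^+(t)\big((1-v_2)f(t)+v_2\bar y\big).
\]
The new element $c_1$ still has $H_0(1-c_1)$ null, and now $v_1(c_1-c_1^2)$ is null.

Apply Lemma~\ref{lem:sharpen} with $D=A$ to $v_1(1-16c_1)_+$. We obtain a sharp $r\in\II$
commuting with $H_0$ and $u$, such that $u(1-c_1-r)$ is null. We may cut $r$ down to the
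region $c_1<\frac18$. Shrink the first chart, and add the chart that
Lemma~\ref{lem:exhaust} gives for $r$. The result tiles $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tiled}]
For each $N$, the conditions $\pi(k_l')\ne0$ and $\operatorname{rank}\pi(k_l')>N$ define
finitely many open subsets of the spectrum of $A$. Order the possible patterns of
membership in these sets by decreasing cardinality. This gives a composition series for
$A$, of length independent of $N$, with the pattern constant on each subquotient.

If some $k_l'$ has rank between $1$ and $N$ on a subquotient, then that subquotient is
stably isomorphic to a subhomogeneous algebra. Each homogeneous stratum of its spectrum is
a countable union of open sets that are spectra of commutative hereditary subalgebras of
quotients of $A$. So the strata have dimension at most $n$. By \cite{Winter04}, the
decomposition rank of a separable subhomogeneous algebra is the largest dimension of a
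stratum. Hence the subquotient has nuclear dimension at most $n$.

The remaining patterns give diffuse ideals. Now apply Proposition~\ref{prp:layer} finitely
many times, starting from the zero quotient.
\end{proof}

\section{Absorbing errors of small rank}\label{sec:absorb}

In this section we show that a colour with large spectral subspaces absorbs small errors.
Fix $\eta>0$ with $1/\eta\in\NN$, and put $G=\{0,\eta,2\eta,\dots,1\}$. The constants
implicit in $O(\eta)$ depend only on $m$ and $n$.

\begin{lem}\label{lem:slide}
Let $h,h'$ be self-adjoint elements of a unital $C^*$-algebra, with spectra within
$O(\eta)$ of $[0,1]$. Suppose that for each $\nu\in G$ there is $a_\nu\ge0$ with
$ha_\nu=h'a_\nu=\nu a_\nu$ and $k[\,|h-h'|\,]\le[a_\nu]$ for all $k$. Then
$\|UhU^*-h'\|=O(\eta)$ for some unitary $U$.
\end{lem}
\begin{proof}
Let $E=\operatorname{diag}(G)$. The ordered eigenvalues of $x\oplus E$ vary by $O(\eta)$ as
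$x$ runs through the relevant interval. So there is a continuous path of unitary matrices
$U(x)$ that conjugates $x\oplus E$ to within $O(\eta)$ of a fixed matrix. Put
$W=U(h')^*U(h)$. Then $\|W(h\oplus E)-(h'\oplus E)W\|=O(\eta)$.

The entries of $W-1$ lie in the ideal $J$ of $C^*(1,h,h')$ generated by $h-h'$. We have
$Ja_\nu=0$, and $[y]\le[a_\nu]$ for all $y\in J_+$. Choose contractions $v_\nu$ with
$v_\nu v_\nu^*\in\her(a_\nu)$ and $v_\nu^*v_\nu$ far out in an approximate identity of $J$.
Let $R$ be the row $(1,(v_\nu))$. Then $U=1+R(W-1)R^*$ is as close to a unitary as we like,
and
\[
Uh-h'U=R\big(W(h\oplus E)-(h'\oplus E)W\big)R^*.
\]
Since $\|R\|^2\le2$, the result follows.
\end{proof}

\begin{ntn}
From now on $A$ is separable and unital with $\nucdim(A)\le m$, and $S\ni1$ is a finite
self-adjoint set of contractions, acting diagonally on $A^r$. All our choices depend on a
parameter $\kappa\in\NN$, which we suppress. We write $x\approx y$ if $\|x-y\|\to0$ as
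$\kappa\to\infty$, and call $x$ \emph{central} if $[x,a]\approx0$ for $a\in S$. An error is
\emph{negligible} if it can be made arbitrarily small for fixed $\kappa$. Only boundedly
many other errors are ever added together; for unbounded families we use direct sums. We
say that $x$ equals $x'$ \emph{modulo} a central element $y\ge0$ if $x-x'$ is within
$O(\eta)$ of $\her(y)$ in the sequence algebra indexed by $\kappa$.
\end{ntn}

A positive contraction $h\in M_r(A)$ is \emph{flat} if there are a completely positive
contraction $\psi$ from $A$ to a finite-dimensional algebra $F$ and an order-zero
contraction $\varphi:F\to A\otimes\Kk$ such that $\|ah-\varphi\psi(a)\|=O(\eta)$ for
$a\in S$ and large $\kappa$. Flatness is preserved by direct sums and by conjugation by
central unitaries.

A \emph{block} $\xx=(K,\psi,q)$ consists of a finite-dimensional Hilbert space $K$, a
unital completely positive map $\psi:A\to B(K)$ and a positive contraction $q$ with
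$[q,\psi(a)]\approx0$ for $a\in S$. A \emph{copy} of $\xx$ with multiplicity module $X$ is
an isometry $V:K\otimes X\to A^r$ with $aVq\approx V\psi(a)q$ for $a\in S$. If
$X=\overline{bA}$, we say that the multiplicity is $b$. We define copies in representations
of $A$ in the same way. A copy of a family of blocks is a single isometry on the direct
sum. For a copy of a family, $V(\bigoplus q\otimes x)V^*$ is central and flat whenever the
$x\in\Kk(X)$ are positive contractions.

Apply Lemma~\ref{lem:charts} to $A\subseteq A_\omega$, cut $t_j$ and $e_j$ down by
$1/\kappa$, and pass to a remote coordinate. The summands give a finite set $L$ of
\emph{types}. For each $l\in L$ we get a block $\xx_l=(K_l,\psi_l,q_l)$ and a copy of it in
$A$, with multiplicity $W_l$. We also get elements
$k_l^{(0)}\prec\dots\prec k_l^{(7)}$ of $1\otimes\Kk(W_l)\subseteq A$. Finally, the elements
$(t_j-1/\kappa)_+^{1/2}(e_j-1/\kappa)_+^{1/2}$ define a map
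$v_0:A\to\bigoplus_lK_l\otimes W_l$ with
\begin{equation}\label{eq:v0}
v_0^*v_0\approx1,\qquad qv_0=v_0,\qquad v_0a\approx\psi(a)v_0\quad(a\in S).
\end{equation}
Here $q=\bigoplus q_l$ and $\psi=\bigoplus\psi_l$. The $l$th component of $v_0$ is
unchanged by right multiplication by $k_l^{(0)}$.

\begin{dfn}
A central element $y\in M_r(A)_+$ has \emph{size at most} $(\rho_l)$ if $y\approx v^*v$ for
a compact operator $v:A^r\to\bigoplus_lK_l\otimes Z_l$ with $qv=v$, $va\approx\psi(a)v$ for
$a\in S$, and $\rk Z_l\le\rho_l$.
\end{dfn}

Sizes are subadditive, and do not increase when $y$ is replaced by $x^*yx$ with $x$ a
central contraction. Taking $v=v_0y^{1/2}$ gives the following estimate. If each
$k_l^{(0)}yk_l^{(0)}$ is negligibly close to an element of rank at most $\rho_l$, then $y$
has size at most $(\rho_l\dim K_l)$.

\begin{prp}\label{prp:absorb}
Let $h$ be a central positive contraction that equals a central flat element $h'$ modulo
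$y$, where $y$ has size at most $(\rho_l)$. Let $V$ be a copy of the blocks $\xx_l$ with
multiplicities $Y_{l,\nu,j}$, for $l\in L$, $\nu\in G$ and $0\le j\le m$. Suppose that
$hV\approx V\bigoplus\nu$ and $\kappa\rho_l\le\rk Y_{l,\nu,j}$. Then $h$ is flat. The same
holds if $V$ is a sum of three copies with asymptotically orthogonal ranges.
\end{prp}
\begin{proof}
Write $y\approx v^*v$, and choose positive contractions $z_l\in\Kk(Z_l)$ that act as an
approximate identity for $v$. Let $k=\lfloor\kappa^{1/3}\rfloor$. By \eqref{eq:robert}, for
each $\nu$ we can place $k$ copies of $z_l$ in $\bigoplus_jY_{l,\nu,j}$. Using $V$ in
additional summands $A^r$, we obtain a central flat element
\[
E=\bigoplus_{l,\nu}\nu\,q_l\otimes z_l^{\oplus k}.
\]

Work in the commutant of $S$ in the sequence algebra. Choose a self-adjoint $d\in\her(y)$
there with $\|h-d-h'\|=O(\eta)$. Each eigenspace of $E$ for $\nu\in G$ contains arbitrarily
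many copies of $y$. So Lemma~\ref{lem:slide} applies to $h\oplus E$ and $(h-d)\oplus E$.

By \eqref{eq:robert} again, $V$ places arbitrarily many copies of $E$ in each eigenspace of
$h$ for $\nu\in G$. So Lemma~\ref{lem:slide} also applies to $h\oplus0$ and $h\oplus E$.
Hence a central unitary conjugates $h\oplus0$ to within $O(\eta)$ of $h'\oplus E$.
\end{proof}

\section{Blocks with small edges}\label{sec:supply}

In this section we construct blocks that will carry the spectral subspaces needed in
Proposition~\ref{prp:absorb}. Their own edges will create errors, so these must be small.

Fix $n\ge1$. A \emph{label} is a pair $(\nu,j)$, where $\nu\in G^{n+1}$ has sum $1$ and
$0\le j\le m$. Since $n\ge1$, each coordinate $\nu_i$ takes every value in $G$.

Fix a continuous function $\partial:[0,1]\to[0,1]$ that is symmetric about $\frac12$,
equals $1$ on $[\frac16,\frac56]$ and vanishes near $0$ and $1$. The \emph{edge} of a block
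is $\partial(q)$. It \emph{lies in} $\Gamma\subseteq L$ if $\partial(q)\approx v^*v$ for an
approximate intertwiner $v:K\to\bigoplus_{l\in\Gamma}K_l\otimes\CC^r$ on whose range the
$q_l$ equal $1$. The edge of a copy with multiplicity $X$ then has size at most $r\rk X$ in
the types of $\Gamma$, and size $0$ in the others. A block \emph{hosts} $l$ if $K$ contains
a copy of $\xx_l$ on which $q\approx1$.

\begin{lem}\label{lem:list}
There are a finite set of blocks and a nondecreasing unbounded function
$F:\NN\to\{1,2,\dots\}$ with the following property. Let $\sigma$ be a representation of
$A$ in which $k_l^{(7)}$ has rank at least $R\ge1$. Then $\sigma$ contains a copy, with
multiplicity $F(R)$, of a block from the set that hosts $l$ and whose edge lies in
$\{l':\operatorname{rank}\sigma(k_{l'}^{(0)})=\infty\}$.
\end{lem}
\begin{proof}
For $\Gamma\subseteq L$ choose $u_\Gamma$ far out in a quasicentral approximate identity of
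the algebraic ideal generated by $\{k_{l'}^{(0)}:l'\in\Gamma\}$. Given $\sigma$, choose a
finite-rank positive contraction $q_\sigma$ that almost commutes with $\sigma(S)$. We
require it to equal $1$ on a copy of $\xx_l$, and on the ranges of those
$\sigma(k_{l'}^{(0)})$ and $\sigma(u_\Gamma)$ that have finite rank. Compression to the
range of $q_\sigma$ gives a block $\xx_\sigma$ hosting $l$. By \eqref{eq:v0}, its edge lies
in the required set.

Consider a sequence $(\sigma_i)$ of such representations. After passing to a subsequence,
the set of types of infinite rank is constant. We may also assume that the ranks are
bounded for the types in some set $\Gamma$, and tend to infinity for the others. Put
$u=u_\Gamma$. The ranks of $\sigma_i(u)$ are bounded. So, passing to a further subsequence,
there are unitaries $\iota$ between their ranges that intertwine the compressions of $u$
and $S$ up to a negligible error.

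Fix $i$ and let $i'$ be large. The components of $v_0$ outside $\Gamma$ map the range of
$q_{\sigma_i}$ into finitely many copies of the $\xx_{l'}$ with $l'\notin\Gamma$. In
$\sigma_{i'}$ we can choose equally many such copies so that they and their images under
$S$ are orthogonal to one another and to the range of $\sigma_{i'}(u)$. This gives an
approximate intertwiner $\jmath$. If $f=1$ near $1$, then
\[
V=\iota f(u)^{1/2}+\jmath(1-f(u))^{1/2}
\]
is an approximate intertwiner, and is approximately isometric on the range of
$q_{\sigma_i}$. So $\sigma_{i'}$ contains a copy of $\xx_{\sigma_i}$. It follows that
finitely many blocks $\xx_\sigma$ suffice for multiplicity one. Otherwise we could choose a
sequence in which no term contains a suitable block of an earlier term.

Suppose also that the rank of $\sigma_i(k_l^{(7)})$ tends to infinity. Enlarge
$q_{\sigma_{i'}}$ so that it equals $1$ on the range of $V$ and on a copy of $\xx_l$
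orthogonal to that range. Put $q=q_{\sigma_{i'}}-Vq_{\sigma_i}V^*$. The components of $v_0$
in $\Gamma$ approximately annihilate $q$. So a slight cut-down of $q$ defines a block that
hosts $l$, has its edge in the required set, and has a copy in a finite sum of blocks
$\xx_{l'}$ with $l'\notin\Gamma$.

Add one such block to our set for each triple consisting of $l$, $\Gamma$ and the set of
infinite types for which one exists. Along any sequence as above, the corresponding block
has copies of unbounded multiplicity. This gives $F$.
\end{proof}

From here on, constants $C$ may depend on $\kappa$ but not on $N$.

\begin{prp}\label{prp:supply}
There is a finite family of blocks $\xx_\lambda$, each hosting a type $l(\lambda)$, with
the following property. For $\omega$-most $N$ there are an integer $s$, copies of the
individual $\xx_\lambda$ in $A$ with multiplicities $b_\lambda$, and commuting central flat
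elements $w_0,\dots,w_n$ with $w=\sum_iw_i\le1$, such that the following hold.
\begin{enumerate}
\item There is a copy of the blocks $\xx_l$, with multiplicity $Y_l$ for each label
$(\nu,j)$, on which $w_i\approx\nu_i$.
\item $s^{-1}\rk k_l^{(4)}\le\varepsilon_N\big(\rk Y_l+\sum_{l(\lambda)=l}\rk b_\lambda\big)$,
where $\lim_\omega\varepsilon_N=0$.
\item The element $w-w^2$ and the edges of the copies of the $\xx_\lambda$ have size at
most $(s^{-1}\rk k_l^{(2)})$.
\item There are positive contractions $k_l^\circ\in\her(k_l^{(2)})\cap(1\otimes\Kk(W_l))$
with $k_l^{(1)}\in\gen{(k_l^\circ-\frac12)_+}$. The element $w$ is negligible on the
$k_l^\circ$ and on the copies of the $\xx_\lambda$.
\end{enumerate}
\end{prp}
\begin{proof}
Choose functions $f^-\prec f_\alpha\prec f^+$ for $1\le\alpha\le N$, where $f^-=1$ near
$[\theta,1]$ and the $f_\alpha$ rise from $0$ to $1$ on disjoint intervals. Take charts for
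$A$ at a coordinate so remote that each summand $\gamma$, with $q=f_\alpha(e)$, is a block
with negligible error. Let $t_\gamma$ be the image of a minimal projection of $\gamma$.

By (C1)--(C3) there are integers $\rho_{\gamma l}$ and $\rho'_{\gamma l}$ as follows. Up to
negligible errors, $\rho_{\gamma l}$ bounds the rank in $\gamma$ of $f^+(e)k_l^{(0)}$, and
also the sum over $\alpha$ of the ranks of $(f_\alpha-f_\alpha^2)(e)k_l^{(0)}$. The part of
$\gamma$ where all $f_\alpha(e)=1$ contains $\rho'_{\gamma l}$ copies of $\xx_l$ inside the
support of $k_l^{(5)}$. Moreover
\[
\sum_\gamma\rho_{\gamma l}\rk f^+(t_\gamma)\le C\rk k_l^{(1)},\qquad
\rk k_l^{(4)}\le C\sum_\gamma\rho'_{\gamma l}\rk f^-(t_\gamma).
\]

Let $D\ge N^2$ be a large integer, and take a much finer system with summands $\beta$. It
gives integers $R_{\gamma\beta}$ with
\[
\rk f^-(t_\gamma)\le\sum_\beta R_{\gamma\beta}\rk f^-(t_\beta),\qquad
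\sum_\beta R_{\gamma\beta}\rk f^+(t_\beta)\le C\rk f^+(t_\gamma).
\]
For each $\gamma$, each $\alpha$, each type and each label, form the operator
\begin{equation}\label{eq:tiles}
f_\alpha(e)\otimes\bigoplus_\beta f_\alpha(t_\beta)^{\oplus\lfloor R_{\gamma\beta}/D\rfloor}.
\end{equation}
Let $w$ be the direct sum of these, for the moment on an abstract module. Let $w_i$ be the
same sum with coefficients $\nu_i$.

Apply \eqref{eq:v0} in a Stinespring dilation of each $\gamma$. This shows that $w$ has
size at most $(CND^{-1}\rk k_l^{(1)})$. Since the $f_\alpha-f_\alpha^2$ have disjoint
supports, $w-w^2$ has size at most $(CD^{-1}\rk k_l^{(1)})$. Take $s=\lfloor D/C\rfloor$.
Statement~(1) holds with
\[
\rk Y_l=N\sum_{\gamma,\beta}\rho'_{\gamma l}\lfloor R_{\gamma\beta}/D\rfloor\rk f^-(t_\beta).
\]
Let $R_{l\beta}$ be the rank in $\beta$ of a projection supplied by (C3) for $k_l^{(6)}$.
Then $R_{\gamma\beta}\le R_{l\beta}$ whenever $\rho'_{\gamma l}\ne0$. Hence
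\begin{equation}\label{eq:supply}
D^{-1}\rk k_l^{(4)}\le\frac CN\rk Y_l+C_N\sum_\beta\min\{1,R_{l\beta}/D\}\rk f^-(t_\beta),
\end{equation}
where $C_N$ does not depend on $D$.

Fix $D'$ much larger than $D$. If the second system is fine enough, then each $\beta$ with
$R_{l\beta}\ge1$ contains $F(\min\{R_{l\beta},D\})$ copies of a block of
Lemma~\ref{lem:list} that hosts $l$, and whose edge lies in types of rank at least $D'$ in
$\beta$. To see this, take an ultraproduct of offending summands. The spectral subspace
where $e$ is bounded below carries a representation of $A$. Apply the lemma there, and lift
the resulting finite-dimensional isometries.

Collect these copies according to the block, the type $l$ and the colour of $\beta$. This
defines the $\xx_\lambda$ and the $b_\lambda$. Their edges satisfy (3) if $D'$ is large.
Since
\[
\sup_{R\ge1}\frac{\min\{1,R/D\}}{F(\min\{R,D\})}\longrightarrow0\qquad(D\to\infty),
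\]
inequality \eqref{eq:supply} gives (2) if $D$ is large.

It remains to place \eqref{eq:tiles} inside $A$. As $N$ varies, the modules measuring its
size define elements of $\gen{k_l^{(2)}}_\infty$ in $A_\omega$.
Proposition~\ref{prp:separate} and \eqref{eq:robert} embed them in the $W_l$, under
orthogonal elements commuting with $A$ and with the copies of the $\xx_\lambda$. Compose
with $v_0$ and pass to coordinates to get the required copy. Finally, replace $b_\lambda$
by a suitable function of $c_0b_\lambda^+$, and let $k_l^\circ$ be a suitable function of
$c_0k_l^{(2)}$. Multiplication by $c_0$ preserves ideals in $A_\omega$. So (4) holds, and
(2) changes only by a constant.
\end{proof}

\section{Subdividing a tiling}\label{sec:receivers}

In this section we split small pieces off the summands of a chart, so that a colour can be
changed on each piece separately. The blocks $\xx_\lambda$ can be split off only where they
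have high multiplicity. Elsewhere we use blocks taken from irreducible representations.

Fix $N$ and the data of Proposition~\ref{prp:supply}. Put $S_1=S\cup\{w\}\cup(1-w)S$.
Copies are now required to respect $S_1$, with $w$ acting as $0$ on the $\xx_\lambda$. Let
$\Sigma$ be a finite self-adjoint set containing $S_1$, the $k_l^{(0)}$, the $k_l^\circ$
and elements implementing the copies of the $\xx_\lambda$. Fix a negligible $\delta<1/N$.
Let $\chi$ rise from $0$ to $1$ on $[\frac13,\frac23]$, and let $\chi'$ fall from $1$ to
$0$ on $[\frac16,\frac14]$.

For each pair $p=(l,\Gamma)$ with $l\in L$ and $\Gamma\subseteq L$, consider the algebraic
ideal generated by $k_l^\circ$ and $\{k_{l'}^{(0)}:l'\in\Gamma\}$. Choose $u_p$ from a
quasicentral approximate identity of it. Choosing these in turn, we arrange that they act
as identities on their generators, and commute with $\Sigma$ and with one another, up to
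errors much smaller than $\delta$. A \emph{core} is a block $(K,\psi,\sigma(u_p))$, where
$\sigma$ is irreducible, $K$ is the range of $\sigma(u_p)$ and is finite dimensional, and
$\psi$ is the compression of $\sigma$.

\begin{lem}\label{lem:cores}
Given $r,k\in\NN$, there are a finite $\Sigma'\subseteq A$ and $\delta'>0$ as follows. Let
$\xx_1,\dots,\xx_k$ be cores of dimension at most $r$, with pairs $p_i=(l_i,\Gamma_i)$. Let
$\sigma$ be a representation on $H$, $Q$ a projection and $V_i:K_i\to QH$ isometries with
\[
\|V_i^*\sigma(a)V_i-\psi_i(a)\|<\delta',\qquad\|(1-Q)\sigma(a)V_i\|<\delta'\qquad(a\in\Sigma').
\]
Then there are orthogonal positive contractions $e_0,e_1,\dots$ and a positive contraction
$z$, such that $1-e_0$, the other $e_j$ and $z$ are supported on a subspace of $QH$ of
dimension at most $kr$, and the following hold up to $\delta$.
\begin{enumerate}
\item The operator $z$ and all sums $\sum_j\zeta_je_j$ with $|\zeta_j|\le1$ commute with
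$\Sigma$, and $(1-z)(1-\sum_je_j)=0$.
\item Each $\xx_i$ has a copy $V_i'$ in $QH$ such that $V_i'\chi(q_i)V_i'^*$ agrees, after
multiplication by $1-z$, with a sum of some of the $e_j$ with $j\ge1$.
\item The operator $\sigma(k_l^{(0)})z$ has rank at most $\sum_{i:\,l\notin\Gamma_i}\dim K_i$.
\end{enumerate}
\end{lem}
\begin{proof}
The conclusions concern operators of bounded rank. So, taking an ultraproduct of
counterexamples, we may assume that the hypotheses hold exactly for all $a\in A$, with each
$\psi_i$ a limit of cores. The identity
$\psi_i(bu_{p_i}a)=\psi_i(b)\psi_i(u_{p_i})\psi_i(a)$ passes to the limit. So on the
invariant subspace generated by $V_iK_i$, the range of $u_{p_i}$ lies in $V_iK_i$. The
subrepresentation $H_i\subseteq QH$ generated by that range is a finite sum of irreducible
representations. Hence so is $\sum_iH_i$.

Fix a decomposition of $\sum_iH_i$ into irreducible summands. For each $i$, a unitary in
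the commutant moves $H_i$ onto a sum of some of them. Use it to define $V_i'$, and mark
those summands with $p_i$.

On each summand, form all products that contain one factor $\chi(u_p)$ or $\chi'(u_p)$ for
each of its marks $p$. The $u_p$ almost commute, so these products can be perturbed to
orthogonal positive contractions. Those with a factor $\chi(u_p)$ are the $e_j$ with
$j\ge1$. The remaining ones, together with the identity off $\sum_iH_i$, add up to $e_0$.
On each summand let $z=\min\{1,\sum_p\partial(u_p)\}$, the sum being over its marks. Then
(1) and (2) hold summand by summand. Statement (3) holds because $\partial(u_p)$ almost
annihilates $k_l^{(0)}$ for $l\in\Gamma$.
\end{proof}

Define $s_1=s<s_2<\cdots$ recursively. Let $r_j\ge s_j$ bound the rank of every
$\sigma(u_p)$ whose generators have rank at most $s_j$. Sort the cores of dimension at most
$r_j$ into finitely many \emph{classes}, so that cores in one class have the same $p$ and
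are unitarily equivalent, on $\Sigma$ and $u_p$, up to $\delta$. Let $n_j\ge2$ bound the
number of classes, and put $s_{j+1}=sn_jr_j$.

A core has \emph{level} $j$ if the generators of $u_p$ have rank at most $s_j$ and every
$k_{l'}^{(0)}$ with $l'\notin\Gamma$ has rank greater than $s_{j+1}$. Take $\Sigma'$ and
$\delta'$ from Lemma~\ref{lem:cores}, valid for any family containing at most one core from
each class of each level $j\le|L|+1$.

\begin{lem}\label{lem:cover}
There are finitely many cores $\xx_\mu$, with pairs $(l(\mu),\Gamma_\mu)$ and levels at
most $|L|+1$. Each hosts $l(\mu)$ on a subspace where $w\approx0$, and has a copy in $A$
with multiplicity $b_\mu$ that excises $\Sigma'$ within $\delta'/2$. There are also
positive elements $x_l$ such that the following hold.
\begin{enumerate}
\item $k_l^{(1)}\in\gen{x_l}+\sum_{l(\mu)=l}\gen{b_\mu}$.
\item If $\xx_\mu$ has level $j$ and $l\notin\Gamma_\mu$, then $n_jr_j[b_\mu^+]\le[x_l]$.
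\item The sizes in Proposition~\ref{prp:supply}(3) are at most $(\rk x_l)$.
\item $\rk x_l\le Cs^{-1}\rk k_l^{(4)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\sigma$ be irreducible with $\|\sigma(k_l^\circ)\|\ge\frac12$. If $\sigma(k_l^\circ)$
has rank greater than $s$, then excision gives $x$ with $\sigma(x)\ne0$ and
$s[x^+]\le[k_l^{(2)}]$. Otherwise there is $j\le|L|+1$ such that no $\sigma(k_{l'}^{(0)})$
has rank in $(s_j,s_{j+1}]$, so $\sigma$ has a core of level $j$. This core hosts $l$
inside the support of $k_l^\circ$. Excision gives a copy with $\sigma(b_\mu)\ne0$ and
$s_{j+1}[b_\mu^{++}]\le[k_{l'}^{(0)}]$ for $l'\notin\Gamma_\mu$. By compactness, finitely
many of these elements $x$ and $b_\mu$ generate an ideal containing $k_l^{(1)}$.

For each $l$ we must now dominate finitely many Cuntz classes, each of which fits $s$ times
into $[k_l^{(2)}]$. Take a fine system of charts. In each summand choose a projection whose
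rank is the largest of their ranks there. By (C1)--(C3), the direct sum of the images of
these projections dominates each class and has rank at most $(m+1)s^{-1}\rk k_l^{(4)}$.
Adding the modules from Proposition~\ref{prp:supply}(3) gives $x_l$, in a matrix algebra
over $A$.
\end{proof}

Let $h\in A_\omega\cap A'$. A \emph{receiver} for a block $(K,\psi,q)$ consists of an
isometry $R:K^+\otimes E\to A_\omega$, an isometry $V:K\to K^+$ and a projection
$P\in B(K^+)$. Here $K^+$ is finite dimensional, $R$ is implemented by an order-zero map
commuting with $h$, and $R(V\otimes1)$ is a copy of the block.

\begin{prp}\label{prp:receivers}
There is $N_1$, independent of $N$, with the following property. Let
$y_\lambda\in\her(b_\lambda)$ satisfy $N_1\rk y_\lambda^+\le\rk b_\lambda$. Let $h$ be
tiled with respect to the pairs $k_l^{(0)}\prec k_l^{(1)}$. Then there are maps
$\psi':A\to\FF'$ and $\varphi':\FF'\to A_\omega$, where $\FF'$ is an ultraproduct of
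finite-dimensional algebras, $\psi'$ is a completely positive contraction and $\varphi'$ is
an order-zero contraction commuting with $h$. The element $c'=\varphi'\psi'(1)$ satisfies
$ac'\approx\varphi'\psi'(a)$ for $a\in S_1$. There are also a central positive contraction
$z$ and finitely many receivers such that the following hold.
\begin{enumerate}
\item $\|(1-z)h(1-c')\|=O(\eta)$, and $z\in\her(z^0+z^1)$, where $z^0$ is null and $z^1$
has size at most $(C\rk x_l)$ at $\omega$-most coordinates.
\item For each receiver and each contraction $b\in\Kk(E)$, the element $R(P\otimes b)R^*$
commutes with $\varphi'(\FF')$, and
\[
\big\|(1-z)\big(R(P\otimes b)R^*c'-R(V\chi(q)V^*\otimes b)R^*\big)\big\|=O(\eta).
\]
\item Suppose that, in some representation, the closed range of $b_\mu$ meets a spectral
subspace of $h$ for an interval in $[\eta,1]$. Then so does the multiplicity space of some
receiver for $\xx_\mu$. The same holds for $y_\lambda$ and $\xx_\lambda$.
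\end{enumerate}
Each $\xx_\lambda$ has at most three receivers, all with $K^+=K$. For these, (3) persists in
the ultraproduct over $N$ of sufficiently remote coordinates.
\end{prp}
\begin{proof}
Let $(\FF,t,e)$ tile $h$, and let $f=1$ on $[\frac18,1]$. Let $z^0$ be a function of $h$
and $c=te$ that equals $1$ where $h\ge\eta/2$ and $c\le\frac78$, and vanishes where $h=0$
or $c=1$. It is null. We work in a summand $\beta$ at a remote coordinate. There we replace
$f(e)$ by a family of orthogonal positive contractions, called \emph{pieces}. To \emph{cut
out} a copy $V$ lying where a piece equals $1$, we replace that piece by $\chi'(q)$ on the
range of $V$, and add the new piece $V\chi(q)V^*$.

\emph{Cutting out the cores.} Let $\rho_\mu$ be the rank in $\beta$ of a projection
supplied by (C3) for $b_\mu$ on the region $e\ge\frac12$. Then $\beta$ contains $\rho_\mu$
copies of $\xx_\mu$. For each level and class that occurs, choose one copy. Apply
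Lemma~\ref{lem:cores} to a Stinespring dilation of $\beta$, with $Q$ the spectral
projection for $e\ge\frac14$. This gives pieces $e_1,e_2,\dots$ and a remaining piece
$f(e)-(1-e_0)$.

Let $N_2$ be large. Cut $\lfloor\rho_\mu/N_2\rfloor$ further copies of each $\xx_\mu$ out of
the remaining piece. We treat the $\mu$ in increasing order of $\rho_\mu$. A dimension
count then lets us keep the copies for different $\mu$, and their images under $\Sigma$,
orthogonal to each other and to the subspace already used.

Let $z_\beta$ be the sum of their edges and the operator $z$ of Lemma~\ref{lem:cores}. The
pieces add up to $f(e)$ off $z_\beta$. By Lemmas \ref{lem:cores}(3) and~\ref{lem:cover}(2),
and for $N_2$ large, the rank of $k_l^{(0)}z_\beta$ is at most $C$ times that of $x_l$ in
$\beta$, up to a negligible error.

\emph{Cutting out the $\xx_\lambda$.} Suppose that $y_\lambda$ has rank $\rho\ge1$ in
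$\beta$ on the region $e\ge\frac12$. By \eqref{eq:robert} and (C2), $\beta$ contains
$\rho_\lambda\ge N_1\rho/C$ copies of $\xx_\lambda$ on the region $e\ge\frac13$. The
elements implementing these copies commute, up to $O(\delta)$, with $z_\beta$ and with all
signed sums of the pieces.

Split the multiplicity space by two functions of $z_\beta$, and compress to the spectral
subspaces where the individual pieces are near $1$. The min-max principle shows that, after
a negligible perturbation, one of two things happens. Either $\rho_\lambda/2$ copies lie
where $z_\beta\ge\frac13$, or $\rho_\lambda/2$ copies each lie where a single piece equals
$1$.

In the second case cut out $\lfloor\rho_\lambda/C'\rfloor$ of them, treating the $\lambda$
in increasing order of $\rho_\lambda$. We keep the copies for different $\lambda$, and
their images under $S_1$, orthogonal. This is again a dimension count, made in each piece,
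and $C'$ depends only on $|S|$ and the blocks $\xx_\lambda$. If $N_1$ is large, both cases
provide at least $\rho$ copies.

Let $z^1$ be the image under $f^+(t)$ of the $z_\beta$ and the new edges. Let
$z=\min\{1,\eta^{-2}(z^0+z^1)\}$. The bound on the size of $z^1$ follows from (C2) and
Lemma~\ref{lem:cover}(3).

\emph{Regrouping.} Apart from one remaining piece in each summand, the pieces have bounded
rank. Sort these, together with the compressions of $S_1$ to their supports, into finitely
many kinds up to $\delta$. The copies of each $\xx_\lambda$ form a kind of their own. Let
$\FF'$ have one matrix algebra for each kind, embedded diagonally across all pieces of that
kind, and one for the support of each remaining piece. Put $\varphi'(x)=f(t)x$. Define
$\psi'$ by compression with the square root of one representative piece of each kind, and
of each remaining piece. The errors in this replacement form a direct sum. This proves the
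assertions about $c'$, and~(1).

Each summand now contains at least $\rho_\mu/(2N_2)$ orthogonal copies of $\xx_\mu$ that
agree with sums of pieces off $z^1$. We use the copy from Lemma~\ref{lem:cores}(2) if
$\rho_\mu<N_2$, and the further copies otherwise. For each of them, let $K^+$ be spanned by
the copy and the supports of its pieces, and let $P$ project onto those supports. Sort
these configurations into finitely many families up to $\delta$, recording the kinds of the
pieces and their identifications. Each family, on the region $t>\frac12$, is a receiver
satisfying~(2).

The copies of $\xx_\lambda$ that were cut out form another receiver. Those lying where
$z_\beta\ge\frac13$ form a receiver with $P=0$. Finally, restrict the original copies of
$\xx_\mu$ and $\xx_\lambda$ to the region where $h>\eta/2$ and $c<\frac78$. These are also
receivers with $P=0$.

For (3), a vector supported where $c\le\frac34$ lies in a receiver of this last sort.
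Otherwise we may assume that it is supported where $t,e>\frac34$. Finitely many partial
isometries of $\FF$ move the projection for $b_\mu$, part by part, into the multiplicity
spaces of receivers. Their images under $\varphi$ commute with $h$, and one of them does not
kill the vector. For $y_\lambda$ a single partial isometry suffices. So this argument uses
boundedly many contractions, and it applies in the ultraproduct over $N$.
\end{proof}

\section{The value of the nuclear dimension}\label{sec:main}

In this section we insert spectral subspaces into the colours and prove our main result.
Its proof is at the end of the section.

\begin{thm}\label{thm:main}
Let $A$ be a separable $C^*$-algebra of finite nuclear dimension. If $A$ is not AF, then
$\nucdim(A)=\max\{1,\abdim(A)\}$.
\end{thm}

We use the next proposition twice, once for the $\xx_\mu$ and once for the $\xx_\lambda$.

\begin{prp}\label{prp:insert}
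Let $h_0,\dots,h_n\in A_\omega$ be positive contractions with sum $1$, commuting with
$S_1$. Suppose that finitely many blocks $\xx$ have copies, with multiplicities $b_\xx$,
implemented by elements that commute with the $h_i$. Suppose that for each $i$ we have
$c_i'$, $z_i$ and receivers for these blocks, satisfying (2) and~(3) of
Proposition~\ref{prp:receivers}. Let $a_\xx\in\gen{b_\xx}_\infty$ and $\delta>0$.

There are orthogonal positive contractions $W_{\nu,j}$, indexed by labels, and unitaries
$U_i\in M_2(A_\omega)$, all central with respect to $S_1$. There are also self-adjoint
elements $D_i$, and elements $h_i^0$ that are central and flat with respect to $S_1$. With
$W=\sum W_{\nu,j}$ and
\[
h_i'=(1-W)^{1/2}h_i(1-W)^{1/2}+\sum_{\nu,j}\nu_iW_{\nu,j},
\]
they have the following properties.
\begin{enumerate}
\item There is a copy of the blocks $\xx$, with multiplicity $X_\xx$ for each label, on
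which $W_{\nu,j}=\chi(q)$. The element $a_\xx$ is within $\delta$ of $\gen{X_\xx}_\infty$.
\item $U_i(h_i'\oplus0)U_i^*=(h_i+D_ic_i')\oplus h_i^0$ modulo the sum of $z_i$ and the
edge of a copy of the $\xx$ with multiplicities in $\gen{b_\xx}_\infty$.
\item $D_i$ commutes with $\varphi_i'$ of the unit ball up to $\delta$, and the spectrum of
$h_i+D_i$ is within $O(\eta)$ of $[0,1]$.
\item There is a contraction $v$ with $v^2=0$, commuting up to $\delta$ with any finite set
given in advance, such that $v^*v$ acts as the identity on $W$, $U_i-1$, $D_i$ and $h_i^0$.
\end{enumerate}
Suppose in addition that $v_1^2=0$, and that $v_1$ commutes with the $h_i$, the copies and
the receivers. Then we can arrange that $v_1$ annihilates $W$, $U_i-1$, $D_i$ and $h_i^0$
up to $\delta$.
\end{prp}
\begin{proof}
Fix $\xx=(K,\psi,q)$ and an irreducible representation $\pi$ of $A_\omega$ with
$\pi(b_\xx)\ne0$. Choose a unit vector $\xi$ in the multiplicity space. For each $i$, split
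$\xi$ into its nonzero components in the spectral subspaces of $h_i$ for the intervals
$[\alpha,\alpha+\eta)$, $\alpha\in G$. Let $\xi_{i\alpha}$ be the normalised components.
For each $\alpha>0$ that occurs, choose a unit multiplicity vector $\zeta_{i\alpha}$ of a
receiver in the same spectral subspace. If $v_1$ is given, choose $\xi$ and the
$\zeta_{i\alpha}$ in its kernel. This is possible because $v_1^2=0$.

Let $T$ contain all the finitely many elements named in the hypotheses, and the set given
in~(4). Choose a finite-rank positive contraction $k_\pi$ that almost commutes with
$\pi(T)$ and equals $1$ on all the spaces $K\otimes\xi_{i\alpha}$ and
$K^+\otimes\zeta_{i\alpha}$. Apply Corollary~\ref{cor:global} to the ranges of the $k_\pi$,
with a tolerance that is negligible compared with $\delta$ and the number and dimensions of
the receivers. We may assume that $I_\pi\subseteq\gen{b_\xx}$.

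By Lemma~\ref{lem:deep}, finitely many pairs $(\xx,\pi)$ suffice, in the following sense.
There are an isometry $\Omega$ and positive contractions $x_\pi\prec x_\pi^+$ on its
multiplicity modules, such that $a_\xx$ is within $\delta$ of $\gen{X_\xx}_\infty$. Here
$X_\xx$ is a sum of submodules on which $x_\pi=1$. We use separate coordinates of $\CC^R$
for each label. Within a label, one coordinate carries all the $\xi_{i\alpha}$, and each
$\zeta_{i\alpha}$ has its own. Define $W_{\nu,j}$ to be the image under $\Omega$ of
\[
\bigoplus_\pi\chi(q)\otimes p_\xi\otimes x_\pi
\]
in the coordinate for $(\nu,j)$, where $p_\xi$ is the projection onto $\CC\xi$. This
gives~(1).

Fix $i$, $\pi$ and a label. Let $H=\operatorname{diag}(\alpha)$ on the span of the
$\xi_{i\alpha}$. If $\alpha=0$ occurs, let $\zeta_{i0}$ be a copy of $\xi$ in the second
summand of $A_\omega^2$. On the copies of $\xx$ given by the $\xi_{i\alpha}$ and the
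$\zeta_{i\alpha}$, the element $h_i\oplus0$ acts as $H\oplus H$, up to $O(\eta)$. Passing
to $h_i'$ replaces the first $H$ by $H(\chi(q)\otimes x_\pi)$, where
\[
H(r)=(1-rp_\xi)^{1/2}H(1-rp_\xi)^{1/2}+r\nu_ip_\xi\qquad(0\le r\le1).
\]

Let $E_\alpha(r)\in[0,1]$ be the ordered eigenvalues of $H(r)$, so that
$E_\alpha(0)=\alpha$. There is a path of unitaries with $U(0)=1$ and
\[
\big\|U(r)(H(r)\oplus H)U(r)^*-H\oplus\operatorname{diag}(E_\alpha(r))\big\|\le\eta.
\]
To get it, rotate one summand onto the other while $r$ is still small, and then diagonalise
approximately. By compactness, a finite set of paths depending only on $\eta$ serves for
all $H$, $\xi$ and $\nu_i$.

Let $U_i-1$ be the image under $\Omega$ of the direct sum of the
$U(\chi(q)\otimes x_\pi)-1$. Then $U_i$ is central, since $U(0)=1$ and all the vectors
involved carry copies of the same block. Up to $O(\eta)$, the element
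$U_i(h_i'\oplus0)U_i^*$ is obtained from $h_i\oplus0$ by adding
$E_\alpha(\chi(q)\otimes x_\pi)-\alpha$ on the copy at each $\zeta_{i\alpha}$. This term
differs from $\chi(q)\otimes(E_\alpha(x_\pi)-\alpha)$ only on the edge.

Let $h_i^0$ be the image of the latter terms for $\alpha=0$. Let $D_i$ be the image of the
direct sum, over $\pi$, labels and $\alpha>0$, of
\[
P\otimes p_{\zeta_{i\alpha}}\otimes(E_\alpha(x_\pi)-\alpha).
\]
The estimate in Proposition~\ref{prp:receivers}(2) holds in each $\pi$ for
$b=p_{\zeta_{i\alpha}}$, by Kaplansky's density theorem. Since $c_i',z_i\in T$, the
isometry $\Omega$ carries it to the direct sum. This proves~(2).

The elements implementing the receivers are also in $T$. So $D_i$ is negligibly close to a
sum of elements $R(P\otimes b)R^*$, one for each receiver. Moreover $h_i$ is within
$O(\eta)$ of $\alpha$ on the summand of $D_i$ indexed by $\alpha$. This proves~(3).

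For (4), leave half of $\CC^R$ unused. Let $v$ be the image of
$\bigoplus_\pi k_\pi\otimes u\otimes x_\pi^+$, where $u$ is a partial isometry from the
used half to the unused half. The last assertion follows from $v_1\in T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound follows from \cite{WZ}. Adjoining an identity changes neither side of the
formula, so we assume that $A$ is unital. Put $n=\max\{1,\abdim(A)\}$. Fix $S$, $\eta$ and
$\kappa$.

For each $N$, apply Proposition~\ref{prp:supply} and Lemma~\ref{lem:cover}. Consider the
ultrapower indexed by $N$. By Proposition~\ref{prp:supply}(2), Lemma~\ref{lem:cover}(4) and
both parts of Lemma~\ref{lem:deep}, there are
$y_\lambda\in\her(b_\lambda)\cap\gen{b_\lambda}_\infty$ with
\begin{equation}\label{eq:first}
x_l^+\in\gen{Y_l}_\infty+\sum_{l(\lambda)=l}\gen{y_\lambda}_\infty.
\end{equation}
For $\omega$-most $N$, the coordinates of the $y_\lambda$ satisfy the hypothesis of
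Proposition~\ref{prp:receivers}.

Fix such an $N$. Theorem~\ref{thm:tiled} gives $h_0,\dots,h_n\in A_\omega\cap A'$ with sum
$1$, tiled with respect to the pairs $k_l^{(0)}\prec k_l^{(1)}$. Apply
Proposition~\ref{prp:receivers} to each. By Lemmas \ref{lem:cover}(1) and~\ref{lem:deep},
\begin{equation}\label{eq:second}
z_i^0k_l^{(0)}\in\gen{k_l^{(1)}}_\infty\subseteq
\gen{x_l}_\infty+\sum_{l(\mu)=l}\gen{b_\mu}_\infty.
\end{equation}
Apply Proposition~\ref{prp:insert} to the cores $\xx_\mu$, with elements $a_\mu$ accounting
for the last sum in \eqref{eq:second}. Require $v$ to commute within $1/N$ with the $h_i$,
the $y_\lambda$, and the copies and receivers of the $\xx_\lambda$. Pass to a coordinate at
which all the relations obtained so far hold within $1/N$. At this coordinate, the $z_i$
and the new edges have total size at most
\[
C\rk x_l+\frac1N\sum_{l(\mu)=l}\rk X_\mu.
\]
Here we have used \eqref{eq:second} and Lemma~\ref{lem:cover}(2).

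Now return to the ultrapower indexed by $N$. Apply Proposition~\ref{prp:insert} to the
original $h_i$ and the $\xx_\lambda$, with multiplicities $y_\lambda$. Take elements
$a_\lambda$ accounting for the last sum in \eqref{eq:first}, and let $v_1$ be the sequence
of the elements $v$ just found. By Lemma~\ref{lem:cover}(3), the new edges have size at
most $(C\rk x_l)$. Pass to a sufficiently remote $N$.

The two applications are supported where $v^*v=1$ and where $v^*v=0$, up to negligible
errors. So we can perform both at once. We obtain central positive contractions
$h_i''\in A$ with sum $1$, and unitaries $U_i$ central with respect to $S_1$. Write $D_i$
for the sum of the two elements so named, and $h_i^0$ likewise. By
Proposition~\ref{prp:receivers}(1),
\begin{equation}\label{eq:model}
U_i(h_i''\oplus0)U_i^*=(h_i+D_i)c_i'\oplus h_i^0
\end{equation}
modulo a central element $y$. By \eqref{eq:first}, if $N$ is remote enough, the size
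$(\rho_l)$ of $y+(w-w^2)$ satisfies
\begin{equation}\label{eq:dominate}
\kappa^2\rho_l\le\rk Y_l+\sum_{l(\lambda)=l}\rk X_\lambda+\sum_{l(\mu)=l}\rk X_\mu.
\end{equation}

Truncate $h_i+D_i$ to a positive contraction $\tilde h_i$, which changes it by $O(\eta)$.
It almost commutes with $\varphi_i'$, uniformly on the unit ball. Averaging over the
unitary group of the finite-dimensional algebra gives an order-zero contraction close to
$\tilde h_i\varphi_i'$. The two parts of $h_i^0$ are almost orthogonal, so their sum is
centrally conjugate to their direct sum, up to a negligible error. Thus the right-hand side
of \eqref{eq:model} is within $O(\eta)$ of an element that is central and flat with respect
to $S_1$. Its compression by $(1-w)^{1/2}$ is therefore flat with respect to $S$.

Finally put
\[
a_i=(1-w)^{1/2}h_i''(1-w)^{1/2},\qquad g_i=a_i+w_i.
\]
Then $\sum_ig_i=1$. Let $x$ be the row $(a_i^{1/2},w_i^{1/2})$. We have $xx^*=g_i$, while
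$x^*x$ equals $a_i\oplus w_i$ modulo $w-w^2$. In any $C^*$-algebra, $xx^*\oplus0$ and
$x^*x\oplus0$ are approximately unitarily equivalent. Apply this in the commutant of $S$ in
the sequence algebra. Together with \eqref{eq:model}, it shows that $g_i\oplus0$ equals a
central flat element modulo an element of size at most $(\kappa\rho_l)$.

Consider the copies of the $\xx_l$ in Proposition~\ref{prp:supply}(1), and those hosted by
the inserted $\xx_\lambda$ and $\xx_\mu$. On the first family $w\approx1$, and on the other
two $w\approx0$. So $g_i\approx\nu_i$ on each copy with label $(\nu,j)$. The three families
have asymptotically orthogonal ranges. Their total multiplicity for each label is the
right-hand side of \eqref{eq:dominate}. Proposition~\ref{prp:absorb} now shows that each
$g_i$ is flat.

Since $S$ and $\eta$ were arbitrary, the corner embedding $A\to A\otimes\Kk$ has nuclear
dimension at most $n$. By \cite[Proposition~1.6]{BGSW}, the nuclear dimension of a
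homomorphism is unchanged by corestriction to a hereditary subalgebra containing its range.
Hence $\nucdim(A)\le n$.
\end{proof}

\section{Tensor products, extensions and graph algebras}\label{sec:consequences}

In this section we use Theorem~\ref{thm:main} to reduce several questions about nuclear
dimension to classical dimension theory. The first consequence is immediate, and answers
\cite[Problem~LXXXI]{STW}.

\begin{cor}
Let $A$ be separable. If no quotient of $A$ has a hereditary subalgebra $C_0(X)$ with
$\dim X\ge2$, then $\nucdim(A)\in\{0,1,\infty\}$.
\end{cor}

\begin{cor}
If $A$ and $B$ are separable, then
\[
\nucdim(A\otimes B)\le\nucdim(A)+\nucdim(B).
\]
\end{cor}
\begin{proof}
We may assume that both dimensions are finite and that they are not both zero. Then
$A\otimes B$ has finite nuclear dimension by \cite[Proposition~2.3]{WZ}. So it suffices to
show that $\abdim(A\otimes B)\le\abdim(A)+\abdim(B)$.

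Consider the irreducible representations of $A$ whose range contains the compact operators.
They are covered by countably many sets $\{\pi:\operatorname{rank}\pi(a)=1\}$ with
$a\in A_+$. Each of these is locally closed, and is the spectrum of a commutative
hereditary subalgebra of a quotient. The same is true for $B$.

Let $C_0(X)$ be hereditary in a quotient of $A\otimes B$. By nuclearity, $X$ is a subspace
of $\operatorname{Prim}(A)\times\operatorname{Prim}(B)$. Applying slice maps to compact
operators shows that both coordinates of each point of $X$ are of the kind just considered.
So $X$ is a countable union of locally closed sets of dimension at most
$\abdim(A)+\abdim(B)$. The countable sum theorem finishes the proof.
\end{proof}

The formula also contains the answers to Problems LXXXII and~LXXXIII of \cite{STW}.

\begin{cor}
If $I$ is an ideal of a separable $C^*$-algebra $A$, then
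$\nucdim(A)=\max\{\nucdim(I),\nucdim(A/I)\}$. The $C^*$-algebra of a countable directed
graph has nuclear dimension at most~$1$.
\end{cor}
\begin{proof}
By \cite[Proposition~2.9]{WZ}, the maximum is a lower bound, and if it is finite then so is
$\nucdim(A)$. Extensions of AF algebras are AF \cite{Brown}. The sum theorem, applied to an
open set and its complement, gives $\abdim(A)=\max\{\abdim(I),\abdim(A/I)\}$. So the first
statement follows from Theorem~\ref{thm:main}.

Graph algebras are obtained from $\CC$, $C(\mathbb{T})$ and Kirchberg algebras by stable
isomorphisms, extensions and direct limits (see \cite[Section~1]{EFS}). These algebras have
nuclear dimension at most~1, and each of the three operations preserves that bound.
\end{proof}

\end{document}
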